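# Chiral random matrix statistics of the staggered Dirac operator at a fixed number of colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Shuryak–Verbaarschot conjecture asserts that chiral symmetry breaking forces the smallest Dirac eigenvalues of a gauge theory to follow chiral random matrix theory. We prove this, up to a possibly random overall scale, for $\mathrm U(N)$ and $\mathrm{SU}(N\ge3)$ lattice gauge theory with at least two dynamical staggered fields in three or more dimensions. The number of colors is fixed and the gauge coupling is arbitrary. In every thermodynamic limit the rescaled eigenvalues form the Bessel process of the chiral Gaussian unitary ensemble, divided by an independent chiral condensate. The eigenvectors are Gaussian, and the partition function in the $\epsilon$-regime is the Gasser–Leutwyler integral averaged over the condensate. At strong coupling in four dimensions we show that the condensate is almost surely positive in a range of theories which includes $\mathrm{SU}(3)$ with two staggered fields. There the ratios of the smallest eigenvalues converge to their random matrix law without further assumptions.

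## 1. Introduction

The use of random matrix theory (RMT) in quantum chromodynamics (QCD) rests on a conjecture of Shuryak, Verbaarschot and Zahed [2]. If chiral symmetry is spontaneously broken, the Dirac eigenvalues of order $1/V$ in a volume $V$ should be distributed as in the chiral Gaussian unitary ensemble ($\chi$GUE), with the condensate setting the scale. The conjecture refines the finite-volume results of Gasser, Leutwyler and Smilga [3]. It has been derived from the partially quenched chiral Lagrangian [4] and confirmed in simulations with staggered fermions [5]. It is also the premise of Kieburg's solution of Wilson RMT [1], a deformation of the $\chi$GUE which models lattice artefacts.

Proofs of universality have mostly concerned mean-field models, such as invariant ensembles [6] and matrices with independent entries [7]. For operators on a finite-dimensional lattice, the strongest results we know require a parameter that scales with the system size $L$. This is a band width of at least $L^{\varepsilon}$ in [8] and a disorder strength of at most $L^{-\varepsilon}$ in [9]. Fixed degree and fixed disorder have been reached on random regular graphs [10]. A lattice gauge theory has no such parameter, and its links are not independent.

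On the side of field theory, Salmhofer and Seiler proved chiral long-range order for $\mathrm U(N)$, $N\le 4$, at infinite coupling [11]. Related results exist for four-fermion models [12]. These works do not determine the statistics of the Dirac eigenvalues.

In this article we derive the $\chi$GUE statistics directly from the lattice measure, in three steps. First, reflection positivity [13, 14] shows that the low modes are delocalized and spatially homogeneous. Second, we consider local changes of the gauge field which are invisible to a given finite set of modes. They turn out to be invisible to the projection of any local function of these modes as well, and this forces the modes to be Gaussian. Third, changing one link acts on a corner of the inverse Dirac operator by a Möbius transformation. Together with Gaussianity, this makes the law of the corner invariant on a Grassmannian, which identifies the eigenvalues.

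Several ingredients have precedents. Sampling a corner of the inverse matrix goes back to Tao and Vu [7]. The measures on the Grassmannian and their relation to the Bessel process are due to Pickrell and Bufetov [15]. Gaussian eigenvectors were obtained on regular graphs by Backhausz and Szegedy with an entropy argument [16]. Limiting characteristic polynomials were studied as functions of Cartwright class by Valkó and Virág [17].

The article is organized as follows. Sec. 2 introduces the model and states the results. In Sec. 3 we construct the microscopic limit, and in Sec. 4 we show that its eigenvectors are Gaussian. The theorems are deduced in Sec. 5, and Sec. 6 lists what remains open. The reflection positivity estimates and an algebraic lemma are proved in the appendices.

## 2. The lattice theory and its microscopic spectrum

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even, $V=L^d$ and $\varepsilon(z)=(-1)^{z_1+\dots+z_d}$. The letter $x$ always denotes an even site and $y$ an odd one. Each link carries a matrix $U_{zz'}=U_{z'z}^\dagger$ in the gauge group $\mathcal G$, whose Lie algebra is $\mathfrak g$.

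The staggered Dirac operator is $D_{zz'}=\eta_{zz'}U_{zz'}$ for nearest neighbours. The signs are $\eta_{z,z+e_\mu}=-\eta_{z+e_\mu,z}=(-1)^{z_1+\dots+z_{\mu-1}}$, with antiperiodic boundary conditions in all directions. With $F$ massless staggered fields, which we call flavors,

$$
D=\begin{pmatrix}0&W\\-W^\dagger&0\end{pmatrix},\qquad 
\mathbb P(dU)=\frac1Z\,|\det W|^{2F}e^{\beta S(U)}\,dU,\qquad S=\sum_p \operatorname{Re}\operatorname{tr}U_p .\tag{2.1}
$$

Here $dU$ is Haar measure and $p$ runs over the plaquettes. Throughout we fix

$$
d\ge3,\qquad F\ge2,\qquad\beta\ge0,\qquad \mathcal G=\mathrm U(N)\ (N\ge1)\quad\text{or}\quad\mathrm{SU}(N)\ (N\ge3).
$$

Constants $C$ may depend on these data but not on $L$.

The eigenvalues of $D$ are $\pm i\lambda_j$ with $0<\lambda_1\le\lambda_2\le\cdots$. We put $s_j=1/(V\lambda_j)$, and $s_j=0$ for $j>NV/2$. The singular vectors satisfy $Wu_j=\lambda_jv_j$ and $W^\dagger v_j=\lambda_ju_j$, and are orthonormal for the product $V^{-1}\sum_z f(z)^\dagger f'(z)$.

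The hard edge $\zeta_1<\zeta_2<\cdots$ of the $\chi$GUE with $F$ flavors is the Bessel process. It is the determinantal process on $(0,\infty)$ with kernel

$$
\sqrt{\zeta\zeta'}\;\frac{\zeta J_{F+1}(\zeta)J_F(\zeta')-\zeta'J_{F+1}(\zeta')J_F(\zeta)}{\zeta^2-\zeta'^2}.
$$

With $\mu=\operatorname{diag}(\mu_1,\dots,\mu_F)$, it satisfies [2, 3, 18]

$$
\mathbb E\sum_j\zeta_j^{-2}=\frac1{4F},\qquad 
\mathbb E\prod_{f,j}\Big(1+\frac{\mu_f^2}{\zeta_j^2}\Big)=\int_{\mathrm U(F)}e^{\operatorname{Re}\operatorname{tr}\mu U}dU .\tag{2.2}
$$

**Theorem 1.** *Every sequence $L\to\infty$ has a subsequence along which*

$$
\Big(\frac1{V\lambda_j}\Big)_{j\ge1}\longrightarrow\Big(\frac{\Sigma}{\zeta_j}\Big)_{j\ge1}\qquad\text{in law in }\ell^2 ,
$$

*where $\Sigma\ge0$ is a bounded random variable independent of the Bessel process $\zeta$. Moreover:*

1. *$\Sigma$ is the valence condensate. Jointly with the eigenvalues, it is the limit of $V^{-1}\operatorname{Tr}(D+K/V)^{-1}$ as $L\to\infty$ and then $K\to\infty$.*
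2. *$\mathbb E\Sigma^2=2F\lim\big\langle(V^{-1}\sum_z\bar\chi_z\chi_z)^2\big\rangle$, where $\chi$ is one of the staggered fields. Thus $\Sigma$ is nontrivial exactly when there is chiral long-range order.*
3. *On $\{\Sigma>0\}$ the eigenvectors, seen from a random point, converge to fields $u_1,v_1,u_2,v_2,\dots$. Given the eigenvalues, the gauge field and a random covariance that does not depend on $j$, these are independent centered complex Gaussian fields.*

**Theorem 2.** *Give the flavors masses $\mu_f/V$ with fixed $\mu_f\ge0$. Along the same subsequence,*

$$
\frac{Z(\mu)}{Z(0)}\longrightarrow \mathbb E\int_{\mathrm U(F)}e^{\Sigma\operatorname{Re}\operatorname{tr}\mu U}dU .
$$

*The law of the eigenvalues converges to that of Theorem 1 reweighted by $\prod_{f,j}(1+\mu_f^2\Sigma^2/\zeta_j^2)$.*

**Theorem 3.** *Let $d=4$, $N\ge3$ and $2\le F\le2N/3$. There is $\beta_0>0$ such that, for $\beta\le\beta_0$, we have $\Sigma>0$ almost surely in every limit. In particular $(\lambda_j/\lambda_1)_j\to(\zeta_j/\zeta_1)_j$ in law as $L\to\infty$, without passing to a subsequence.*

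We do not prove that $\Sigma$ is deterministic. At a first order transition it should not be.

## 3. Construction of the microscopic limit and some of its properties

Subsection 3.1 collects the estimates at finite volume. The limit is constructed in subsection 3.2. Its behaviour under a change of links is described in subsection 3.3, and the condensate is defined in subsection 3.4.

### 3.1. Estimates at finite volume

We write

$$
G=W^{-1},\qquad R^K=(D+K/V)^{-1},\qquad g^K=\tfrac12(R^K+R^{K\dagger}),\qquad \xi(E)=\prod_j(1-E^2s_j^2).
$$

Kernels such as $G(y,x)$ are $N\times N$ blocks, and $\|\cdot\|$ is the Hilbert–Schmidt norm. Let $\mathbb E_K$ be the expectation in the theory where all flavors have mass $K/V$. Its density with respect to $\mathbb P$ is proportional to $\xi(iK)^F$.

For a real antisymmetric function $t$ on links, put $h_z=\sum_{z'}t_{zz'}$ and define

$$
D[t]_{zz'}=\sqrt{1+t_{zz'}^2}\,D_{zz'}\ \ (z\ne z'),\qquad D[t]_{zz}=i\varepsilon(z)h_z,
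$$

$$
J_K[t]=\det\big(1+(D[t]-D)R^K\big)\prod_{e}(1+t_e^2)^{-N/2}.
$$

**Proposition 1.** *For $0\le K\le V$ the following hold.*

*(a) $|\mathbb E_K\,J_K[t]J_K[t']|\le1$ for all $t,t'$.*

*(b) Every minor of $G$ of order $k$ satisfies $\mathbb E|\det G_{IJ}|^{2F}\le C^k$. Moreover $\mathbb E\,\xi(iK)^F\le e^{CK}$ and $\mathbb E_K\|R^K(y,x)\|^2\le C$.*

*(c) There is a random variable $A\ge1$ with $\mathbb EA\le2$ such that, simultaneously for all $K>0$ and $\Omega\subset\Lambda$,*

$$
\xi(iK)\le Ae^{CK},\qquad \frac1V\sum_{z\in\Omega}\operatorname{tr}g^K(z,z)\le C\Big(\frac{|\Omega|}V\Big)^{1/4}+\frac{2\log A}K .
$$

*(d) $\limsup_L\mathbb E\,\xi(E)^2\le1$ for every real $E$.*

*(e) Fix $K>0$, put $w_j=K^2s_j^2/(1+K^2s_j^2)$, and let $Q_\ell$ be a cube of even side $\ell$. Then*

$$
\lim_{\ell\to\infty}\limsup_{L\to\infty}\ \mathbb E_K\sum_{j,l}w_jw_l\Big|\ell^{-d}\sum_{y\in Q_\ell}u_j(y)^\dagger u_l(y)-\delta_{jl}\Big|^2=0 .
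$$

*The same holds for the $v_j$, and with $\mathbb E$ in place of $\mathbb E_K$.*

The proof is given in Appendix A.

By (b), $\sum_js_j^2=V^{-2}\sum_{x,y}\|G(y,x)\|^2$ is bounded in $L^2$. By (c), $\sum_jw_j\le CK+\log A$ for all $K$. This bounds both the number of $s_j\ge1/K$ and the sum of the remaining $s_j^2$. Hence

$$
\lim_{J\to\infty}\sup_L\ \mathbb E\sum_{j>J}s_j^2=0 .\tag{3.1}
$$

### 3.2. The limit

Choose independent uniform points $z_0,z_1,\dots$ in $(2\mathbb Z)^d/L\mathbb Z^d$. We identify the neighbourhood of $z_i$ with the $i$-th *copy* of $\mathbb Z^d$ in $\Gamma=\mathbb N_0\times\mathbb Z^d$.

Choose also independent *probes* $b_i$ on the even sites and $\tilde b_i$ on the odd sites, with independent complex Gaussian entries of variance $1/V$. They produce the fields

$$
a_i=Gb_i=\sum_js_j\gamma_{ji}u_j,\qquad \tilde a_i=G^\dagger\tilde b_i=\sum_js_j\tilde\gamma_{ji}v_j ,\tag{3.2}
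$$

and the numbers $\tilde b_{i'}^\dagger Gb_i=\sum_js_j\overline{\tilde\gamma_{ji'}}\gamma_{ji}$. The coefficients $\gamma=(\gamma_{ji},\tilde\gamma_{ji})$ are independent standard complex Gaussians, independent of $U$ and the $z_i$.

Let $\mathcal X$ be the collection of the links on $\Gamma$, the kernels $R^K$ on $\Gamma\times\Gamma$ for $K\in\mathbb N_0$, the fields (3.2) on $\Gamma$, and the numbers $\tilde b_{i'}^\dagger Gb_i$. These variables are tight. For $R^K$ this follows from (b), the identity $R^K=R^0-(K/V)R^0R^K$ and the Cauchy–Schwarz inequality. The values of $u_j,v_j$ on $\Gamma$ are bounded in $L^2$.

We pass to a subsequence along which $(\mathcal X,s,u,v,\gamma,A)$ converges in law, and we keep the same letters for the limit. By (3.1) the expansions (3.2) survive in the limit, and so do

$$
\begin{aligned}
R^K(y,y')&=\sum_j\frac{Ks_j^2}{1+K^2s_j^2}u_j(y)u_j(y')^\dagger ,\\
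R^K(y,x)&=G(y,x)-\sum_j\frac{K^2s_j^3}{1+K^2s_j^2}u_j(y)v_j(x)^\dagger=-R^K(x,y)^\dagger ,\\
G(y,x)&=\sum_js_ju_j(y)v_j(x)^\dagger\qquad\text{if $x$ and $y$ lie in different copies.}
\end{aligned}\tag{3.3}
$$

The block $R^K(x,x')$ is given by the first line with $v_j$ in place of $u_j$. In the limit $DR^K=R^KD=1$. The fields $a_i,\tilde a_i$, and the $u_j,v_j$ with $s_j>0$, are *solutions*, meaning that $D$ annihilates them.

The restrictions of $(U,R^K,u,v)$ to the individual copies are exchangeable. Let $\mathcal S$ be generated by $s$ and their de Finetti measure. Given $\mathcal S$, the copies are independent and identically distributed, and each is stationary under $(2\mathbb Z)^d$. For fields built from one copy and from $(\mathcal S,\gamma)$ we put

$$
\langle f,f'\rangle=\mathbb E\Big[2^{-d}\sum_{z\in\{0,1\}^d}f(z)^\dagger f'(z)\,\Big|\,\mathcal S,\gamma\Big].
$$

By (e), the $u_j$ with $s_j>0$ are orthonormal for this product. Let $\mathcal H$ be their closed span, and let $\tilde{\mathcal H}$ be that of the $v_j$. By (e) and $L^2$ approximation, the cube averages of $f^\dagger f'$ converge in probability to $\langle f,f'\rangle$ for $f,f'\in\mathcal H$. This gives the following property.

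**(H)** *Finitely many linearly independent elements of $\mathcal H$, or of $\tilde{\mathcal H}$, are almost surely linearly independent as functions on a single copy.*

### 3.3. Changing finitely many links

Replace $U$ by $U'$ on a finite set $\mathcal L$ of links in copy $0$, and put $\delta=D'-D$. The new data $\mathcal X'$ are given by

$$
R'^K=R^K-R^K\delta(1+R^K\delta)^{-1}R^K,\qquad a_i'=a_i-R^0\delta(1+R^0\delta)^{-1}a_i ,\tag{3.4}
$$

and similarly for the other probe variables. The inverses exist for almost every $U'$, because their determinants are analytic in $U'$ and equal $1$ at $U'=U$.

Sample $U'$ with Haar density proportional to

$$
w(\mathcal X,U')=\det(1+R^0\delta)^Fe^{\beta(S'-S)} .\tag{3.5}
$$

At finite $L$ this is a heat bath step, so $(\mathcal X,\mathcal X')$ has the same law as $(\mathcal X',\mathcal X)$. The weight is continuous and the map (3.4) is almost everywhere continuous, so the symmetry persists in the limit.

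Consequently the law of finitely many links is absolutely continuous. Moreover, a property holds almost surely for $\mathcal X$ if and only if it holds for $\mathcal X'$, for almost every $\mathcal X$ and Haar-almost every $U'$.

### 3.4. The condensate

By (c) the limiting function $\xi$ has exponential type $\Sigma\le C$. This defines $\Sigma$. By (d) and Fatou's lemma,

$$
\int_{\mathbb R}\frac{\xi(E)^2}{1+E^2}\,dE<\infty\quad\text{almost surely.}
$$

If $s_1>0$, then $\xi(E)/(1-Es_1)$ is a nonzero entire function in $L^2(\mathbb R)$. The Paley–Wiener theorem then gives $\Sigma>0$.

Levinson's theorem [19] states that the positive zeros of an even function of exponential type $\Sigma$, with only real zeros and with $\int\log^+|\xi|/(1+E^2)\,dE<\infty$, have density $\Sigma/\pi$. Hence

$$
\Sigma=0\iff s\equiv0,\qquad js_j\to\frac\Sigma\pi,\qquad \lim_{K\to\infty}\sum_j\frac{2Ks_j^2}{1+K^2s_j^2}=\Sigma .\tag{3.6}
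$$

At finite $L$ the last sum equals $V^{-1}\operatorname{Tr}R^K$. This proves part 1 of Theorem 1.

Apply (c) to $\Omega=\{z:\operatorname{tr}g^K(z,z)>M\}$. The expectation of $\operatorname{tr}g^K(z,z)$ over this event is at most $CM^{-1/4}+C/K$. So the entries of $g^K$, $K\in\mathbb N$, are uniformly integrable in the limit.

By the Dunford–Pettis and Mazur theorems, for any sequence $K_n\to\infty$ there are deterministic convex combinations of $(g^{K_m})_{m\ge n}$ which converge on each copy, in $L^1$ and almost surely. The limit $\rho$ is a positive semidefinite kernel which does not mix parities. It satisfies

$$
D\rho=0,\qquad \mathbb E\Big[2^{-d}\sum_{x\in\{0,1\}^d}\operatorname{tr}\rho(x,x)\,\Big|\,\mathcal S\Big]=\frac\Sigma2 ,\tag{3.7}
$$

and likewise on the odd sites.

## 4. Gaussian eigenvectors

In subsection 4.1 we state an algebraic property of generic gauge fields. It is used in subsection 4.2 to determine the projection of a local function onto $\mathcal H$. The Gaussian law follows in subsection 4.3.

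### 4.1. Products of solutions

Consider a finite sum $\Theta(y,x)=\sum_ip_i(y)c_i(x)^\dagger$, where the $p_i$ and $c_i$ are solutions on $\mathbb Z^d$ of arbitrary growth. We call $\Theta$ *current-free* if

$$
\operatorname{Re}\operatorname{tr}\big(XW_{xy}\Theta(y,x)\big)=0\qquad\text{for all links }(x,y)\text{ and all }X\in\mathfrak g .
$$

**Lemma 2.** *Let $U$ have absolutely continuous finite-dimensional marginals. Almost surely, for every current-free $\Theta$ and every finite set $Q$, the $z\in(2\mathbb Z)^d$ for which $\Theta$ does not vanish on $(Q+z)\times(Q+z)$ have density zero.*

The proof is in Appendix B. It is there that $\mathrm{SU}(2)$ has to be excluded. We note one consequence.

**(P)** *Let $u,v$ be an odd and an even solution, jointly stationary with $U$. Almost surely, $uv^\dagger$ is not current-free unless $u\equiv0$ or $v\equiv0$.*

Indeed, the event that $uv^\dagger$ is current-free while $u|_Q\ne0$ and $v|_Q\ne0$ occurs along a set of translates of density zero. By stationarity it has probability zero. Now let $Q$ exhaust $\mathbb Z^d$.

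### 4.2. Invisible changes of the gauge field

By the *mark* of a copy we mean either its links $U$, or the pair $(U,R^\infty)$. The second choice is allowed only once we know that $R^K$ converges in probability on each copy to a kernel $R^\infty$.

By (3.3), the entries of $R^K$ between different copies tend to zero as $K\to\infty$. Since $R^K-R'^K=R^K\delta R'^K$, almost every change of links in copy $0$ leaves the marks of the other copies unchanged.

**Proposition 3.** *Let $q$ be a $\mathbb C^N$-valued field supported on one odd coset of $(2\mathbb Z)^d$ in each copy. Let $q(y)$ be a fixed bounded continuous function of finitely many entries of the mark and of $a_1,\dots,a_k,\tilde a_1,\dots,\tilde a_k$, as seen from $y$. Almost surely on $\{\Sigma>0\}$, the projection $\psi=\sum_j\langle u_j,q\rangle u_j$ lies in the span of $a_1,\dots,a_k$. The same holds with the parities exchanged.*

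*Proof. Step 1: recovering $\psi$ from $\mathcal X$.* For $z$ in copy $0$ define

$$
\psi^K_+(z)=K\lim_{n\to\infty}\frac1{2^dn}\sum_{i=1}^n\sum_{r\in\{0,1\}^d}R^K\big(z,(i,r)\big)\,q(i,r).
$$

Define $\psi_-^K$ in the same way with $R^{K\dagger}$. By the law of large numbers and (3.3),

$$
\psi^K_\pm=\sum_j\langle u_j,q\rangle\,\frac{K^2s_j^2\,u_j\mp Ks_j\,v_j}{1+K^2s_j^2}.
$$

Both fields converge to $\psi$ in conditional $L^2$ as $K\to\infty$. Fix a sequence $K_n$ along which both converge almost surely, and construct $\rho$ from it. Then $\psi$ and $\rho$ are measurable functions of $\mathcal X$.

*Step 2: finite changes.* Fix $\mathcal X$ and $\mathcal L$. For almost every $U'$, all the limits in Step 1 exist for $\mathcal X'$, and the marks of the copies $i\ge1$ are those of $\mathcal X$.

Take two such configurations $\mathcal X^1,\mathcal X^2$ and put $\delta=D^2-D^1$. Suppose that their fields $a_j,\tilde a_j$, $j\le k$, agree outside a finite subset of copy $0$. Then $q$ is the same for both on all copies $i\ge1$. The resolvent identity gives

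$$
\psi_+^{1,K}=(1+R^{1,K}\delta)\,\psi_+^{2,K},\qquad \psi_-^{1,K}=(1-R^{1,K\dagger}\delta)\,\psi_-^{2,K}.
$$

Put $\phi_\pm^K=\delta\psi^{2,K}_\pm$. Since $\delta$ is anti-Hermitian,

$$
\operatorname{Re}\,\phi_\pm^{K\dagger}\psi_\pm^{1,K}=\pm\,\phi_\pm^{K\dagger}g^{1,K}\phi_\pm^K .
$$

Along $K_n$ the left side has the same limit for both signs. The right sides have opposite signs, so this limit is zero. The vectors $\phi_+^{K_n}$ converge to $\delta\psi^2$ and are supported in a fixed finite set. Taking the convex combinations which define $\rho^1$, we obtain

$$
\rho^1\,\delta\,\psi^2=0 .\tag{4.1}
$$

*Step 3: infinitesimal changes.* Let $\dot\delta$ be the variation of $D$ under a finitely supported variation $\dot W_{xy}\in\mathfrak gW_{xy}$. Call it *invisible* if each of $\dot\delta a_j$ and $\dot\delta\tilde a_j$, $j\le k$, is the image under $D$ of a finitely supported field. We claim that almost surely

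$$
\rho\,\dot\delta\,\psi=0\qquad\text{for every invisible }\dot\delta .\tag{4.2}
$$

Fix $\mathcal X$, $\mathcal L$ and a finite set $Q$ in copy $0$. Let $\Phi$ map $U'$ to the restrictions of $a'_j,\tilde a'_j$, $j\le k$, to $\Gamma\setminus Q$. By (3.4) this is an analytic map into a finite-dimensional affine space. Off a null set its rank is locally constant. There its fibres are the leaves of a smooth foliation with tangent space $\ker d\Phi$.

The restriction of $\psi'$ to the endpoints of $\mathcal L$ is a measurable function of $U'$. By Fubini's theorem and the Lebesgue density theorem, it is approximately continuous along the fibre at almost every point $U^1$. So we can let $U^2\to U^1$ within the fibre, from any prescribed limiting direction, through points to which Step 2 applies and with $\psi^2\to\psi^1$ on these sites. Dividing (4.1) by the distance gives $\rho^1\dot\delta\psi^1=0$ for all $\dot\delta\in\ker d\Phi$.

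If $\dot\delta a_j=Df$, then the variation of $a_j$ is $-R^0Df=-f$. Every invisible variation therefore lies in $\ker d\Phi$ once $\mathcal L$ and $Q$ are large enough. By subsection 3.3 this proves (4.2).

*Step 4: duality.* Given all the data, sample a centered complex Gaussian field $c$ on the even sites of copy $0$ with covariance $\rho$. It is a solution, and by (4.2) the functional $\dot\delta\mapsto\operatorname{Re}c^\dagger\dot\delta\psi$ vanishes on invisible variations.

The real dual of the finitely supported fields modulo their images under $D$ is the space of all solutions. Hence there are solutions $c_j,\tilde c_j$ such that

$$
\Theta=\psi c^\dagger-\sum_{j\le k}a_jc_j^\dagger-\sum_{j\le k}\tilde c_j\tilde a_j^\dagger
$$

is current-free. Let $\mathcal E_Q$ be the event that

$$
\psi|_Q\notin\operatorname{span}(a_j|_Q)\qquad\text{and}\qquad c|_Q\notin\operatorname{span}(\tilde a_j|_Q).
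$$

On $\mathcal E_Q$ the kernel $\Theta$ cannot vanish on $Q\times Q$. To see this, apply a linear functional that kills the $a_j|_Q$ but not $\psi|_Q$. Lemma 2 and stationarity give $\mathbb P(\mathcal E_Q)=0$ for every $Q$. So almost surely, as functions on copy $0$, either $\psi\in\operatorname{span}(a_j)$ or $c\in\operatorname{span}(\tilde a_j)$.

On $\{\Sigma>0\}$, (3.7) shows that $c\neq0$ with positive probability given $(\mathcal S,\gamma)$. By (3.6) and (H), the $v_j$ span an infinite-dimensional space of functions on copy $0$. The $\tilde a_j$ are nondegenerate Gaussian combinations of them, with coefficients independent of $c$. A nonzero $c$ therefore lies in their span with probability zero.

Thus $\psi\in\operatorname{span}(a_j)$ on copy $0$ with positive probability given $(\mathcal S,\gamma)$. By (H) the same relation holds in $\mathcal H$. ∎

### 4.3. The Gaussian law

**Proposition 4.** *On each copy $R^K$ converges in probability to a kernel $R^\infty$ with Hermitian part $\rho$. On $\{\Sigma>0\}$, given $(\mathcal S,U,R^\infty)$, the fields $u_j,v_j$ are independent centered complex Gaussian fields with covariance $2\rho/\Sigma$ on their respective sublattices. With $B(y,x)=R^\infty(y,x)$,*

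$$
G(y,x)=B(y,x)+\sum_js_ju_j(y)v_j(x)^\dagger .\tag{4.3}
$$

*Proof.* On $\{\Sigma=0\}$ we have $R^K=R^0$. We therefore work on $\{\Sigma>0\}$, conditionally on $\mathcal S$.

Let $\varphi$ be a bounded continuous local function of the mark, and let $l_j,\tilde l_j$ be finitely supported fields. For $f\in\mathcal H^k$ and $\tilde f\in\tilde{\mathcal H}^k$ put

$$
\Psi(f,\tilde f)=\mathbb E\Big[\varphi\,\exp\Big(i\operatorname{Re}\sum_j(l_j^\dagger f_j+\tilde l_j^\dagger\tilde f_j)\Big)\,\Big|\,\mathcal S\Big].
$$

Differentiate in $f_j$ in a direction $f'\in\mathcal H$, at the point $(f,\tilde f)=(a,\tilde a)$. By stationarity, the derivative is a finite combination of terms $\operatorname{Re}\langle q,f'\rangle$ with $q$ as in Proposition 3. It therefore vanishes when $f'\perp a_1,\dots,a_k$.

The Gaussian law of $(a,\tilde a)$ has full support. By continuity, the same statement holds at all linearly independent families $f$ and $\tilde f$.

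Any two orthonormal $k$-frames can be joined to a third frame $f''$ orthogonal to both, along paths $f\cos\tau+f''\sin\tau$. The velocity of such a path is orthogonal to the current frame. So $\Psi$ is constant on orthonormal frames, separately in $f$ and in $\tilde f$. Using a countable determining family of test functions, we conclude that the law of $(\text{mark},u,v)$ given $\mathcal S$ is invariant under separate finite unitary rotations of the sequences $(u_j)$ and $(v_j)$.

We now use the classical argument for rotatable sequences [20]. By de Finetti's theorem, the pairs $(u_j,v_j)$ are independent and identically distributed given $\mathcal S$, the mark and their empirical law. This law has finite variance. It is preserved by normalized sums and by separate phase rotations. By the central limit theorem it is that of two independent centered complex Gaussian fields, with some covariance $\mathcal C$.

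First take the mark to be $U$. By (3.3), (3.6) and the law of large numbers, $g^K\to\Sigma\mathcal C/2$ in probability, so $\mathcal C=2\rho/\Sigma$. The series in (4.3) converges in conditional $L^2$, and (3.3) shows that $R^K(y,x)$ converges to $G(y,x)$ minus this series.

Thus $R^\infty$ exists. Repeating the argument with the mark $(U,R^\infty)$ completes the proof. ∎

This proves part 3 of Theorem 1.

## 5. Application to lattice QCD

We identify the eigenvalues in subsection 5.1, add masses in subsection 5.2, and treat strong coupling in subsection 5.3.

### 5.1. The Bessel process

Let $\vartheta=(\Sigma,U,R^\infty)$, with $U$ and $R^\infty$ taken on copy $0$. A change of links in copy $0$ preserves $\Sigma$, since by (3.7) it is an average of $\operatorname{tr}\rho$ over the other copies. It transforms $R^\infty$ as in (3.4).

By (H) and (P), on $\{\Sigma>0\}$ there is almost surely a link with $u_1(y)\ne0$ and $v_1(x)\ne0$. On such a link $\rho(x,x)\ne0$ and $\rho(y,y)\ne0$. It therefore suffices to fix a link $(x,y)$ and to work on the event that $\Sigma$, $\rho(x,x)$ and $\rho(y,y)$ are all nonzero.

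Factor $\rho(z,z)=L_zL_z^\dagger$ with $L_z$ of full column rank $r_z$, and fix $n\ge N$. Border the block $G(y,x)$ with $n-r_x$ columns from the probes $b_i$ and $n-r_y$ rows from the probes $\tilde b_i$. Extend $L_z$ to $L_z\oplus\sqrt{\Sigma/2}\,\mathbb 1$, and extend $B=B(y,x)$ by zeros. By Proposition 4 the bordered matrix equals

$$
B+L_yYL_x^\dagger,\qquad Y=\frac2\Sigma\sum_js_j\,\hat u_j\hat v_j^\dagger .\tag{5.1}
$$

Here $\hat u_j,\hat v_j\in\mathbb C^n$ are independent standard Gaussian vectors, independent of $(s,\vartheta)$. In particular the conditional law $\nu_\vartheta$ of $Y$ is invariant under $\mathrm U(n)\times\mathrm U(n)$.

Now change $W_{xy}$ to $W_{xy}+\omega$, extend $\omega$ by zeros, and put

$$
\kappa=L_x^\dagger\,\omega(1+B\omega)^{-1}L_y,\qquad P_x=(1+\kappa\kappa^\dagger)^{-1/2},\qquad P_y=(1+\kappa^\dagger\kappa)^{-1/2}.
$$

Put also $\tilde L_y=(1+B\omega)^{-1}L_y$ and $\tilde L_x^\dagger=L_x^\dagger(1+\omega B)^{-1}$. By (3.4) the new bordered matrix is

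$$
(1+B\omega)^{-1}B+\tilde L_y\,Y(1+\kappa Y)^{-1}\tilde L_x^\dagger .
$$

The same formula applied to $R^\infty$ gives

$$
B'=(1+B\omega)^{-1}B+\tilde L_y\kappa^\dagger P_x^2\tilde L_x^\dagger,\qquad L_z'=\tilde L_zP_z ,
$$

where $L'_z$ is determined up to a unitary factor which plays no role. Subtracting, we find

$$
Y'=P_y(Y-\kappa^\dagger)(1+\kappa Y)^{-1}P_x^{-1}.\tag{5.2}
$$

This is the action on the graph of $Y$, a point of the Grassmannian $\mathrm{Gr}(n,2n)$, of the unitary matrix

$$
\mathcal M=\begin{pmatrix}P_x&P_x\kappa\\-P_y\kappa^\dagger&P_y\end{pmatrix}.
$$

The matrix $\mathcal M$ depends only on $(\vartheta,U')$. Furthermore,

$$
\frac{\det(1+Y^\dagger Y)}{\det(1+Y'^\dagger Y')}=|\det P_x(1+\kappa Y)|^2,\qquad 
\det\big(1+G(y,x)\omega\big)=\det(1+B\omega)\det(1+\kappa Y).\tag{5.3}
$$

Let $n(\mathcal X)=\int w\,dU'$ be the normalization of the heat bath step (3.5). It satisfies $n(\mathcal X')=n(\mathcal X)/w$. Multiplying the law of $(\mathcal X,\mathcal X')$ by $\sqrt{n(\mathcal X)n(\mathcal X')}$ shows that the measure $\mathbb P(d\mathcal X)\,dU'\sqrt w$ is symmetric under $\mathcal X\leftrightarrow\mathcal X'$.

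Multiply it further by the symmetric factor $[\det(1+Y^\dagger Y)\det(1+Y'^\dagger Y')]^{F/2}$. By (5.3), the result is a measure in $(\vartheta,U')$ times

$$
\tilde\nu_\vartheta(dY)=\det(1+Y^\dagger Y)^F\,\nu_\vartheta(dY).
$$

By uniqueness of disintegration, $\mathcal M_*\tilde\nu_\vartheta$ is proportional to $\tilde\nu_{\vartheta'}$ for almost every $(\vartheta,U')$. Hence $\tilde\nu_\vartheta$ is invariant under both $\mathcal K=\mathrm U(n)\times\mathrm U(n)$ and $\mathcal M^{-1}\mathcal K\mathcal M$.

For almost every $U'$ we have $\kappa\ne0$. Indeed, its derivative at $U'=U$ is $L_x^\dagger XW_{xy}L_y$, which does not vanish for all $X\in\mathfrak g$. Then $\mathcal M$ is neither block diagonal nor block antidiagonal, so it does not normalize $\mathcal K$.

The group $\mathcal K$ acts irreducibly on the real space of off-diagonal blocks in $\mathfrak u(2n)$. The two connected subgroups therefore generate $\mathrm U(2n)$. Since $\tilde\nu_\vartheta$ is finite on bounded sets, it is a multiple of the invariant measure $\det(1+Y^\dagger Y)^{-2n}dY$ of the Grassmannian. We have shown that

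$$
\nu_\vartheta(dY)\propto\det(1+Y^\dagger Y)^{-2n-F}dY\qquad\text{for every }n\ge N.\tag{5.4}
$$

Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $Y$. Under (5.4) the variables $t_j=(1+\sigma_j^2)^{-1}$ have density proportional to

$$
\prod_{i<j}(t_i-t_j)^2\prod_jt_j^F\qquad\text{on }[0,1]^n .
$$

This is the Jacobi unitary ensemble, for which $(2n\sqrt{t_j})_j$ converges in law to $(\zeta_j)_j$ [21]. So $\sigma_j/n\to2/\zeta_j$ in law.

On the other hand, (5.1) and the law of large numbers give $\sigma_j/n\to2s_j/\Sigma$ in probability. The terms with $j>J$ contribute only $4\Sigma^{-2}\sum_{j>J}s_j^2$ to the conditional mean of $\|Y/n\|^2$.

Thus, given $\vartheta$, the sequence $(\Sigma/s_j)_j$ is the Bessel process. This proves the main statement of Theorem 1. Part 2 follows from (2.2), uniform integrability and the identity $\langle(V^{-1}\sum_z\bar\chi_z\chi_z)^2\rangle=2\,\mathbb E\sum_js_j^2$. ∎

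### 5.2. Massive flavors

We have $Z(\mu)/Z(0)=\mathbb E\prod_f\xi(i\mu_f)$. By Theorem 1 and (2.2), Theorem 2 follows once $\xi(iK)^F$ is uniformly integrable for each $K>0$.

By Proposition 1(b), it suffices to show that $\xi(iK)=\prod_j(1-w_j)^{-1}$ is tight under $\mathbb E_K$. The sum $\sum_jw_j$ is tight under $\mathbb E_K$, because $\prod_j(1+w_j)=\xi(i\sqrt2K)/\xi(iK)$ has bounded expectation. It remains to exclude $V\lambda_1\to0$.

Take a subsequential limit under $\mathbb E_K$, around one random point, of the following variables:

- the links, the numbers $V\lambda_j\in[0,\infty]$ and the vectors $u_j,v_j$;
- the blocks of $R^k$ on single links, for rational $0<k\le K$;
- the entire function $p(k)=\det(D+k/V)/\det(D+K/V)=\prod_j\big(1+(k^2/K^2-1)w_j\big)$.

Tightness follows from (b), the bound on $\sum_jw_j$ and the spectral expansion of $R^k-R^K$. The same expansion gives, as $k\to0$,

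$$
R^k=\Pi/k+O(1),\qquad \Pi=\sum_{j:\,V\lambda_j\to0}(u_ju_j^\dagger+v_jv_j^\dagger).
$$

The heat bath symmetry of subsection 3.3 holds here as well. Resampling one link multiplies $p(k)$ by a constant times $\det(1+R^k\delta)$. This factor is a polynomial in $U'$ and equals $1$ at $U'=U$. For almost every $U'$ it therefore cannot raise the order of the zero of $p$ at $k=0$. By symmetry it cannot lower that order either.

So $\det(1+R^k\delta)$ stays bounded as $k\to0$ for almost every $U'$. Being a polynomial of bounded degree, it stays bounded together with its derivatives. Its second derivative at $U'=U$ is

$$
2k^{-2}\sum_{j,l}|v_j(x)^\dagger\dot W_{xy}u_l(y)|^2+O(k^{-1}),
$$

where the sum runs over the indices occurring in $\Pi$.

If $V\lambda_1\to0$, it follows that $u_1v_1^\dagger$ is current-free. By Proposition 1(e) neither factor vanishes identically. This contradicts (P) and proves Theorem 2. ∎

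### 5.3. Strong coupling

Suppose that $\mathbb P(\Sigma=0)>0$, and let $\mathbb E_0$ denote the expectation conditioned on this event. On it $R^0$ vanishes between different copies. The event is preserved by changes of links and by lattice symmetries. Put

$$
T(z-z')=\mathbb E_0\|R^0(z,z')\|^2,\qquad M_e=W_{xy}G(y,x)\quad\text{for a link }e=(x,y).
$$

Since $\sum_yW_{xy}G(y,x)=1$, we have $\mathbb E_0\operatorname{tr}M_e=N/(2d)$. We derive incompatible upper and lower bounds on $T(e_1)=\mathbb E_0\|M_e\|^2$.

**The upper bound.** Place a finitely supported $t$ on each of $n$ copies. The determinant $J_0$ is real, because $D[t]$ is anti-Hermitian of even dimension. Proposition 1(a) and Fatou's lemma show that its square has expectation at most $1$ in the limit.

On $\{\Sigma=0\}$ this determinant factorizes over the copies, so $\mathbb E\big[\mathbb E[J_0[t]^2|\mathcal S]^n;\Sigma=0\big]\le1$ for all $n$. Hence $\mathbb E_0J_0[t]^2\le1$. Now insert the expansion

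$$
J_0[\tau t]=1+\frac{\tau^2}2\Big(\sum_{z,z'}h_zh_{z'}\|R^0(z,z')\|^2+\sum_et_e^2\,(2\operatorname{Re}\operatorname{tr}M_e-N)\Big)+O(\tau^3),
$$

whose coefficients are square integrable by (b). This gives

$$
\sum_{z,z'}h_zh_{z'}T(z-z')\le N\Big(1-\frac1d\Big)\sum_et_e^2 .\tag{5.5}
$$

Let $c(p)=d^{-1}\sum_\mu\cos p_\mu$ and $\pi=(\pi,\dots,\pi)$. Taking $t$ to be a gradient shows that

$$
\hat T(p)\le\frac{N(1-1/d)}{2d\,(1-c(p))}\qquad\text{away from }p=0 ,\tag{5.6}
$$

in the sense of distributions. Since $T$ vanishes on even vectors, $\hat T(p+\pi)=-\hat T(p)$. As $T$ is bounded, $\hat T$ is an integrable function plus two opposite atoms at $0$ and $\pi$. The atom at $0$ is the limit of $\ell^{-2d}\sum_{z,z'\in Q_\ell}T(z-z')$.

We show that this atom vanishes. Inequality (5.5) also holds at finite $L$ with the unconditioned expectation. Apply it with $h=\ell^{-d}1_{Q_\ell}-V^{-1}$ and the $t$ of least norm, and let $L\to\infty$. Since $d\ge3$, we get

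$$
\mathbb E\;\ell^{-2d}\sum_{z,z'\in Q_\ell}\|R^0(z,z')\|^2\le2\,\mathbb E\sum_js_j^2+o(1)\qquad(\ell\to\infty).
$$

By (4.3), the event $\{\Sigma>0\}$ contributes at least

$$
2\,\mathbb E\sum_js_j^2\Big(\ell^{-d}\sum_{y\in Q_\ell}|u_j(y)|^2\Big)\Big(\ell^{-d}\sum_{x\in Q_\ell}|v_j(x)|^2\Big)
$$

to the left side. By (e) and Fatou's lemma, the lower limit of this expression is at least $2\,\mathbb E\sum_js_j^2$. So the contribution of $\{\Sigma=0\}$ tends to zero, and there is no atom.

Let $\int$ denote the normalized integral over the Brillouin zone. By (5.6) and the Cauchy–Schwarz inequality,

$$
\frac{2d\,T(e_1)}N=\frac{4d}N\int_{c>0}c\,\hat T\le\Big(1-\frac1d\Big)\int\frac{|c|}{1-|c|}\le\Big(1-\frac1d\Big)\Big(I-1+\sqrt{I(I-1)}\Big).
$$

Here $I=\int(1-c^2)^{-1}=\int(1-c)^{-1}$. For $d=4$ one has $I=1.239\ldots<5/4$ [22]. Therefore

$$
\frac{2d\,T(e_1)}N<\frac34\cdot0.81=0.6075 .\tag{5.7}
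$$

**The lower bound.** Let $H_a$ be an orthonormal basis of the traceless Hermitian matrices, and write $M=M_e$. Under $W_{xy}\to e^{i\tau H}W_{xy}$, the derivative of $M$ is $iHM-iMHM$. The derivative of the logarithm of the determinant weight is $-2F\operatorname{Im}\operatorname{tr}HM$.

Integrate by parts in the law (3.5), with the observable $\operatorname{Im}\operatorname{tr}H_aM$. Using (5.7) to bound the plaquette term, we get

$$
\mathbb E_0\sum_a\Big[\operatorname{Re}\operatorname{tr}H_a^2M-\operatorname{Re}\operatorname{tr}(H_aM)^2-2F(\operatorname{Im}\operatorname{tr}H_aM)^2\Big]=O(\beta).
$$

Write $M=m\mathbb 1+M_0$ with $M_0$ traceless. Then

$$
\sum_aH_a^2=N-\frac1N,\qquad \sum_a\operatorname{tr}(H_aM)^2=(N^2-1)m^2-\frac1N\operatorname{tr}M_0^2,\qquad \sum_a(\operatorname{Im}\operatorname{tr}H_aM)^2\le\|M_0\|^2 .
$$

Hence

$$
\frac{N^2-1}{2d}\le\mathbb E_0\Big[(N^2-1)|m|^2+\Big(2F+\frac1N\Big)\|M_0\|^2\Big]+C\beta .
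$$

Since $\|M\|^2=N|m|^2+\|M_0\|^2$, it follows that

$$
\frac{2d\,T(e_1)}N\ge\min\Big\{1,\frac{N^2-1}{2FN+1}\Big\}-C\beta\ge\frac8{13}-C\beta
$$

for $N\ge3$ and $F\le2N/3$. As $8/13>0.615$, this contradicts (5.7) for small $\beta$.

Thus $\Sigma>0$ almost surely. The limiting law of the ratios $\lambda_j/\lambda_1$ is then the same along all subsequences, which proves Theorem 3. ∎

## 6. Conclusions

For staggered quarks at a fixed number of colors, a nonzero condensate forces $\chi$GUE statistics at every gauge coupling. The only freedom left in the microscopic spectrum is its scale. The same scale determines the $\epsilon$-regime partition function, which is the group integral underlying [1] at zero index and without the Wilson term. For four-dimensional $\mathrm{SU}(3)$ with two staggered fields at strong coupling, the eigenvalue ratios converge unconditionally.

Several questions remain. We have not shown that $\Sigma$ is deterministic away from phase coexistence, nor that it equals the condensate obtained by taking $V\to\infty$ at fixed mass first. Its positivity at weak coupling is not addressed.

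The assumption $F\ge2$ enters through Proposition 1, so the one-flavor and quenched theories are not covered. The exclusion of $\mathrm{SU}(2)$ is expected, since that theory belongs to the symplectic class. Finally, a derivation of Wilson RMT itself would require matrix elements of the Wilson term between low modes to a precision $V^{-1/2}$, which our method does not provide.

## Appendix A. Derivation of Proposition 1

### A.1. Reflection positivity and part (a)

Write the determinants as Berezin integrals of $\exp\bar\chi(m+D[t^f])\chi$, one for each flavor $f$, with $m=K/V$. Put $\sigma_z^f=\bar\chi_z^f\chi^f_z$. Let $\mathcal Z[t]$ be the full integral, including the gauge field and the factors $(1+(t_e^f)^2)^{-N/2}$.

Cut the torus into halves $\Lambda_\pm$ by two opposite hyperplanes which bisect links, and let $r$ be the reflection. A gauge transformation sets the crossing links to $1$.

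The product of the signs $\eta$ is $-1$ around every plaquette and every straight closed line. A change of sign of the Grassmann variables therefore brings them to the form $\eta_{z,rz}=1$ on crossing links with $z\in\Lambda_+$, and $\eta_{rz,rz'}=-\eta_{zz'}$ for $z,z'\in\Lambda_+$.

Let $\theta$ be the antilinear, order-reversing map with

$$
\theta\chi_z=\bar\chi_{rz},\qquad \theta\bar\chi_z=\chi_{rz},\qquad \theta\varphi(U)=\overline{\varphi(rU)}
$$

as in [13]. It maps the action in $\Lambda_+$ to the action in $\Lambda_-$ with the reflected field $t$. For $\mathcal A,\mathcal B$ supported in $\Lambda_+$, the Berezin–Haar integral satisfies $\int\mathcal A\,\theta\mathcal B=\int_+\mathcal A\;\overline{\int_+\mathcal B}$.

Expanding the crossing plaquettes gives a sum of terms $\varphi\,\theta\varphi$. For each color and flavor, a crossing link with $t=\tan\alpha$ contributes

$$
\cos\alpha\,(1+\sigma\,\theta\sigma)+i\varepsilon(z)\sin\alpha\,(\sigma+\theta\sigma)+\bar\chi\,\theta\bar\chi+\chi\,\theta\chi ,\qquad \sigma=\bar\chi\chi .\tag{A.1}
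$$

In the basis $1,\sigma,\bar\chi,\chi$ this has the form $\sum\mathcal U_{IJ}\,\chi_I\,\theta\chi_J$. The matrix $\mathcal U$ is unitary and preserves parity, and it is the identity at $\alpha=0$. The product over colors, flavors and crossing links has the same form, with the tensor product of these matrices.

At $t=0$ this proves reflection positivity. In general the Cauchy–Schwarz inequality gives

$$
|\mathcal Z[t]|^2\le\mathcal Z[t^+]\,\mathcal Z[t^-],
$$

where $t^\pm$ is the symmetric extension of $t|_{\Lambda_\pm}$ which vanishes on the crossing links.

By (A.1), $\mathcal Z$ is continuous on the compact set of angles $|\alpha|\le\pi/2$. Among the maximizers of $|\mathcal Z|$, choose one with the most links on which all $t^f$ vanish. If some link has $t^f\ne0$, reflect across it. Both $t^+$ and $t^-$ are then maximizers, and one of them has more such links. Thus $|\mathcal Z[t]|\le\mathcal Z[0]$, which contains (a).

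### A.2. Parts (b) and (c)

Reflection positivity implies the chessboard estimate [14]. For real polynomials $\mathcal A_z$ in the variables $\sigma^1,\dots,\sigma^F$ of one site, it reads

$$
\Big|\Big\langle\prod_z\mathcal A_z(\sigma_z)\Big\rangle\Big|\le\prod_z\Big\langle\prod_{z'}\mathcal A_z(\sigma_{z'})\Big\rangle^{1/V}.
$$

We first note that $Z\ge C^{-V}$. The weight $|\det W|^{2F}$ is a nonnegative polynomial of bounded degree in each link. Its Haar integral over one link is therefore at least a constant times its value at $U_e=1$. At $U\equiv1$ the eigenvalues of $-D^2$ are $4\sum_\mu\sin^2p_\mu$, and $\prod_{p_1}|2\sin p_1|=4$, so $\det D\ge1$. Masses only increase $Z$.

For site-dependent masses, $\det(D+m)/\det D=\sum_{I,J}m_Im_J|\det G_{IJ}|^2$. All coefficients of $\det(D+m)$ are thus nonnegative. For $K\le V$, the Taylor coefficients at $m=K/V$ are at most $(2+2d)^{NV}$. So each monomial $\mathcal A_z\ne1$ contributes a factor at most $C$ to the chessboard estimate.

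Take $\mathcal A_z=\prod_f(\sigma^f)^{k_z}/k_z!$, where $k_z$ is the number of indices of $I\cup J$ at the site $z$. This gives the bound on the minors. Minkowski's inequality then gives

$$
\big(\mathbb E\,\xi(iK)^F\big)^{1/F}\le\sum_k\frac{C^kK^{2k}}{k!^2}\le e^{CK}.
$$

In the massive theory, $\langle\sigma^1_x\sigma_y^1\rangle=\mathbb E_K[\operatorname{tr}g^K(x,x)\operatorname{tr}g^K(y,y)+\|R^K(y,x)\|^2]\le C$. This completes (b).

For (c), let $\Omega$ consist of odd sites; even sites are treated in the same way. The Cauchy–Binet formula and the Cauchy–Schwarz inequality give

$$
\det(1+m^21_\Omega GG^\dagger1_\Omega)\le\sum_kK^{2k}\Big(\frac{|\Omega|}V\Big)^{k/2}A_k,\qquad A_k=\frac{N^k}{V^kk!}\Big(\sum_{|I|=|J|=k}|\det G_{IJ}|^4\Big)^{1/2}.
$$

By (b), $\mathbb EA_k\le C_1^k/k!^2$. Put $A=\sum_kk!^2A_k/(2C_1)^k$. Then the determinant is at most $A\exp\big(CK(|\Omega|/V)^{1/4}\big)$. Taking all odd sites gives the first bound in (c).

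For the second, let $f(t)=t/(1+t)$. This function is concave and $f(t)\le\log(1+t)$. Hence

$$
\frac KV\sum_{y\in\Omega}\operatorname{tr}g^K(y,y)=\operatorname{Tr}1_\Omega f(m^2GG^\dagger)\le\log\det(1+m^21_\Omega GG^\dagger1_\Omega).
$$

### A.3. Parts (d) and (e)

Take $t_{xy}=\tau$ on all links, so that $D[t]=\sqrt{1+\tau^2}\,D+2di\tau$. Choose $\tau$ such that $E/V=2d\tau/\sqrt{1+\tau^2}$. Then (a) with $K=0$ gives

$$
\mathbb E\,\xi(E)^2\le(1+\tau^2)^{N(d-1)V}\longrightarrow1 ,
$$

which is (d).

For (e), let $h$ be equal to $\ell^{-d}1_{Q_\ell}-V^{-1}$ on the odd sites and to zero on the even sites. It has mean zero. Let $t$ be the field of least norm with divergence $h$. Then

$$
J_K[\tau t]J_K[-\tau t]=1+\tau^2\Big(\operatorname{Tr}(hg^K)^2+\sum_et_e^2\big(2\operatorname{Re}\operatorname{tr}W_{xy}R^K(y,x)-N\big)\Big)+O(\tau^4).
$$

By symmetry, the expectation of $\operatorname{Re}\operatorname{tr}W_{xy}R^K(y,x)$ is a positive multiple of $\mathbb E_K\operatorname{Tr}DR^K\ge0$. So (a) yields

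$$
\mathbb E_K\operatorname{Tr}(hg^K)^2\le N\sum_et_e^2=\frac NV\sum_{p\ne0}\frac{|\hat h(p)|^2}{2\sum_\mu(1-\cos p_\mu)} .
$$

The left side is $K^{-2}$ times the expectation in (e). As $L\to\infty$ the right side becomes an integral. For $d\ge3$ this integral tends to zero as $\ell\to\infty$, by dominated convergence. The statement for $\mathbb E$ follows from $\xi(iK)\ge1$ and (b). ∎

## Appendix B. Derivation of Lemma 2

Fix the number $r$ of terms in $\Theta$ and a cube of side $\ell$. Call an odd vector $v$ *good* if, almost surely, every current-free $\Theta$ with $r$ terms has $\Theta(x+v,x)\ne0$ for at most $C_{r,v}\ell^{d-1}$ sites $x$ of each such cube. It suffices to show that all odd vectors are good.

### B.1. A counting principle

Choose a unit lattice vector $e$ and slice the cube into layers orthogonal to it. A solution satisfies

$$
p(z+e)=-D_{z,z+e}^{-1}\Big(D_{z,z-e}\,p(z-e)+\sum_{e'\perp e}D_{z,z+e'}\,p(z+e')\Big),\tag{B.1}
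$$

where $e'$ runs over unit lattice vectors.

So the $2r$ solutions in $\Theta$ are polynomial functions of the links and of their values $\varpi$ on the first two layers and the lateral faces. The real dimension of $\varpi$ is at most $Cr\ell^{d-1}$. Order the links by putting those parallel to $e$ first, and the others layer by layer. The values of a solution in one layer then depend only on $\varpi$ and on links preceding that layer.

Suppose that to each site $x$ away from the boundary we attach a layer and two polynomial conditions with the following properties.

- The condition $\mathsf N_x$ involves only $\varpi$ and links preceding the layer.
- The equation $\mathsf E_x$ involves in addition only links of that layer within a bounded distance of $x$.
- If $\mathsf N_x$ holds, then $\mathsf E_x$ fails for some value of these last links.

Take $m$ sites far enough apart that their sets of last links are disjoint, and fix $\varpi$. A nontrivial polynomial equation on a connected compact group has codimension at least one. Proceeding layer by layer, the semialgebraic set of gauge fields which satisfy $\mathsf N_x$ and $\mathsf E_x$ at all $m$ sites has codimension at least $m$.

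If $m>\dim\varpi$, the union of these sets over $\varpi$ still has positive codimension, and so is Haar null. Hence, almost surely and simultaneously for all $\varpi$, at most $O(\ell^{d-1})$ sites satisfy both conditions.

### B.2. Three applications

*Unit vectors are good.* Let $v=e'\perp e$. Let $\mathsf E_x$ be the current-free condition on the link $(x,x+v)$, and let $\mathsf N_x$ be the condition $\Theta(x+v,x)\ne0$.

If $\mathsf E_x$ held for every value $U$ of this link, then $\operatorname{Re}\operatorname{tr}U\Theta(x+v,x)$ would be constant on $\mathcal G$. It would then equal its Haar mean, which is zero. The real span of $\mathcal G$ is the space of all complex matrices, because $\mathcal G$ acts irreducibly and contains a non-real scalar. This would force $\Theta(x+v,x)=0$. So the counting principle applies.

*If $ke'$ is good for an odd $k\ge1$, then so is $(k+2)e'$.* Choose $e\perp e'$ and put $y=x+ke'$. Let $\mathsf E_x$ be the equation $\Theta(y,x)=0$, and let $\mathsf N_x$ be the condition $\Theta(y-e+e',x-e-e')\ne0$.

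Apply (B.1) to both arguments of $\Theta(y,x)$. Exactly one term contains both of the links $(y-e,y-e+e')$ and $(x-e,x-e-e')$. It equals $\Theta(y-e+e',x-e-e')$ multiplied on both sides by unitary matrices. Multiplying the two links separately by a nontrivial central element isolates this term. So the principle applies. Since $\mathsf E_x$ holds at all but $O(\ell^{d-1})$ sites, $\mathsf N_x$ holds at only $O(\ell^{d-1})$ sites.

*If $v$ is good and $v\cdot e\ge1$, then $v-e+e'$ is good for every $e'\perp e$.* Put $y=x+v$. Let $\mathsf E_x$ be the equation $\Theta(y,x)=0$, and let $\mathsf N_x$ be the condition $\Theta(y-e+e',x)\ne0$.

The values at $x$ do not depend on the links in the layer of $y-e$. By (B.1), the link $(y-e,y-e+e')$ enters $\Theta(y,x)$ in a single term, which is nonzero under $\mathsf N_x$. So the principle applies again.

Finally, let $v$ be any odd vector. Choose $e$ with $v\cdot e\ge0$. The vector $|v|_1e$ is good by the first two applications, and $v$ is reached from it by steps of the third kind. ∎
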